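\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,esint,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{\sc Theorem}[section]
\newtheorem{corollary}{\sc Corollary}[section]
\newtheorem{proposition}{\sc Proposition}[section]
\newtheorem{lemma}{\sc Lemma}[section]
\newtheorem{definition}{\sc Definition}[section]
\newtheorem{remark}{\sc Remark}
\def\div{\operatorname{div}}
\def\curl{\operatorname{curl}}
\def\tr{\operatorname{tr}}
\def\spt{\operatorname{spt}}
\def\dist{\operatorname{dist}}
\def\p{\partial}
\def\R{\mathbb R}
\def\D{\mathcal D}
\def\OO{\mathcal O}
\def\A{\mathcal A}
\def\W{\mathcal W}
\def\K{\mathcal K}
\def\Sy{\mathcal S}
\def\Op{\Omega^+}
\def\Om{\Omega^-}
\def\La{\Lambda}
\def\ep{\epsilon}

\title[Smooth splash singularities for vortex sheets]
{On the existence of smooth splash singularities for vortex sheets and the sharp regularity that prevents them}
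\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A fluid interface forms a {\it splash} singularity if it touches itself while staying locally smooth. For two irrotational ideal fluids in the plane, this is known to be impossible. We show that it does happen when the trapped fluid is turbulent, and we find the H\"older exponent which separates the two cases. In two and three dimensions, for all positive densities, and with or without surface tension, we construct unforced solutions of the two-phase Euler equations whose interface and outer fluid are $C^\infty$ up to the time of self-intersection. The trapped fluid is a weak solution. It can be chosen continuous, with the total energy conserved, or else in $L^1_tC^\alpha_x$ for any $\alpha<1/2$. Conversely, there is no splash if the rotational part of the velocity lies in $L^1_tC^{1/2}_x$.
\end{abstract}

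\maketitle
\tableofcontents

\section{Introduction}

\subsection{Splash singularities and the air cushion}
Water surrounded by vacuum can strike itself in finite time with no loss of smoothness \cite{CCFGG1,CCFGG2,CS1}. When the vacuum is replaced by air, the air has to leave the gap first. Fefferman, Ionescu, \& Lie \cite{FIL} and Coutand \& Shkoller \cite{CS2} proved that it cannot do so, provided that the flow is planar and irrotational and that the interface and the water stay regular.

This leaves open whether the collision is prevented by the presence of the air or by the regularity of its motion. We show that regularity is what matters, and that the critical H\"older exponent is $1/2$. In particular, the Kolmogorov--Onsager exponent $1/3$ lies on the side where the cushion can fail.

The exponent has a simple origin. A gap of thickness $h$ between two smooth surfaces has width at least $c\sqrt h$. The air particles on the interface obey a Burgers equation with a regular force, and they cannot spread apart quickly. The gap can therefore be emptied only by air which moves relative to these particles. If the velocity has $C^\alpha$ norm $K(t)$, the relative speed is at most $Kh^\alpha$, so that roughly
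$$h'\gtrsim -h-K(t)\,h^{\alpha+1/2}\,.$$
For integrable $K$, this excludes contact exactly when $\alpha\ge 1/2$. Our main task is to show that, below this exponent, the momentum equation gives no further obstruction.

\subsection{The two-fluid incompressible Euler equations}
Let $d=2$ or $3$, and let $\D\subset\R^d$ be a smooth bounded domain. The {\it water} occupies $\Op(t)\Subset\D$, the {\it air} occupies $\Om(t)=\D\setminus\overline{\Op(t)}$, and $\Gamma(t)=\p\Op(t)$. We write $n$ for the unit normal pointing into the air, $H=\div_\Gamma n$, and $e_d$ for the vertical unit vector. The equations are
\begin{subequations}\label{euler}
\begin{alignat}{2}
\rho^\pm(\p_tu^\pm+u^\pm\cdot\nabla u^\pm)+\nabla p^\pm&=-\rho^\pm g e_d\,,\quad \div u^\pm=0&&\qquad\text{in }\Omega^\pm(t)\,,\label{bulk}\\
p^+-p^-&=\sigma H\,,\quad (u^+-u^-)\cdot n=0&&\qquad\text{on }\Gamma(t)\,.\label{jump}
\end{alignat}
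\end{subequations}
The interface has normal speed $u^+\cdot n$, and $u^-$ is tangent to $\p\D$. The constants $\rho^\pm>0$, $\sigma\ge0$ and $g\ge0$ are arbitrary throughout.

\subsection{Outline of the paper}
Section \ref{sec_def} defines the class of solutions, and Section \ref{sec_main} states the results. Sections \ref{sec_trace} and \ref{sec_gap} contain the estimates which exclude a splash. In Section \ref{sec_mean}, we construct a mean flow which empties the gap and solves the equations up to a Reynolds stress. In Section \ref{sec_osc}, we replace stresses by oscillations.

To exceed the exponent $1/3$, we concentrate the oscillations in short bursts of time. A burst normally sends a large pressure through the whole fluid, and this would destroy the jump condition on $\Gamma(t)$. In Section \ref{sec_burst}, we use Newton's theorem on radial potentials to split the stress into a part whose pressure has compact support and a very small remainder. Only the first part is removed by bursts. The proofs are completed in Section \ref{sec_proof}.

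\subsection{A brief history of prior results}

\subsubsection{Splash singularities for one and two fluids}
Splash singularities for water waves were discovered by Castro, C\'ordoba, Fefferman, Gancedo, \& G\'omez-Serrano \cite{CCFGG1,CCFGG2}, and were obtained in three dimensions in \cite{CS1}. For $\sigma>0$, the two-fluid problem is locally well-posed \cite{CCS,SZ}. The no-splash theorems \cite{FIL,CS2} were extended by Bulut \cite{Bu} and Hao \cite{Hao} to a viscous or conducting second phase, under a priori bounds. All four results are planar. Section \ref{sec_trace} is a $d$-dimensional form of the Burgers structure found in \cite{FIL,CS2}. Coutand \cite{Co} proved finite-time breakdown for certain two-fluid data, and C\'ordoba, Enciso, \& Grubic \cite{CEG} found stationary self-touching interfaces of class $C^{2,\alpha}$. We know of no earlier two-fluid solution whose interface reaches self-intersection while it and the water remain smooth.

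\subsubsection{Kinematic obstructions to contact}
Starovoitov \cite{St} showed that $C^{1,1}$ rigid bodies cannot collide in an incompressible flow of class $L^1_tW^{1,d+1}_x$. Section \ref{sec_gap} follows his idea of measuring the flux out of the gap, although our boundaries deform and the fluid slips along them. For generalized SQG patches, see \cite{JZ,KL}; the range treated by Jeon \& Zlato\v s also corresponds to velocities of class $C^{1/2}$.

\subsubsection{Convex integration}
De Lellis \& Sz\'ekelyhidi \cite{DS1,DS2} brought the method of Nash \cite{Na} to the Euler equations. We use their localized plane waves, Galilean frames and Beltrami flows, and the planar flows of \cite{Ch}. Treating one direction at a time is done as in \cite{Na,IV}. Compactly supported H\"older solutions, with exponents below $1/3$, were constructed in \cite{IO,EPP}. Mengual \& Sz\'ekelyhidi \cite{MS} constructed weak solutions in which a vortex sheet opens into a turbulent zone; in ours, the sheet stays sharp. The use of bursts and of a temporal corrector is due to Cheskidov \& Luo \cite{CL}, who obtained solutions in $L^1_tC_x^{1-\ep}$ on the torus, where the pressure need not be localized.

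\section{Two-fluid flows with a smooth interface}\label{sec_def}

The superscript $\top$ denotes the part of a vector tangent to $\Gamma(t)$. We write $\|\cdot\|$ for the supremum norm in space. The H\"older seminorm $[\,\cdot\,]_\alpha$ is taken over pairs of points joined by a segment in the given fluid, and $\|\cdot\|_{C^\alpha}=\|\cdot\|+[\,\cdot\,]_\alpha$. We always set $\tau=T-t$.

\begin{definition}[Two-fluid flow]\label{def_flow}
A two-fluid flow on $[t_0,T)$ is a solution of \eqref{euler} in the following sense.
\begin{enumerate}
\item $\Gamma(t)$ is a smooth family of closed embedded hypersurfaces which moves with $u^+$, and $(u^+,p^+)$ is a smooth solution of \eqref{bulk} on $\overline{\Op(t)}$.
\item The combined velocity $u$ belongs to $L^2_{loc}([t_0,T);L^2(\D))$, is divergence-free, and is tangent to $\p\D$. In the sense of distributions, $\p_t1_{\Om}+\div(1_{\Om}u)=0$ and
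\begin{equation}\label{weak}
\p_t(\rho u)+\div(\rho u\otimes u)+\nabla p=-\rho ge_d-\sigma Hn\,\delta_{\Gamma(t)}\,.
\end{equation}
\item For almost every $t$, $u^-$ is continuous on $\overline{\Om(t)}$. Its trace $U$ on $\Gamma(t)$ is smooth in space and time for $t<T$. With $D_t=\p_t+U\cdot\nabla$,
\begin{equation}\label{trace}
U\cdot n=u^+\cdot n\,,\qquad \rho^-(D_tU+ge_d)^\top+\nabla_\Gamma(p^+-\sigma H)=0\,.
\end{equation}
\end{enumerate}
The flow is {\rm classical near the interface} if, for $t<T$, $(u^-,p^-)$ is smooth in a one-sided space-time neighborhood of the interface.
\end{definition}

For a flow which is classical near the interface, \eqref{trace} follows from \eqref{euler}. For $d=3$, we write $\curl_\Gamma U$ for the surface curl of $U^\top$, which is the normal component of the vorticity. It is transported along $\Gamma(t)$ as a two-form, so it vanishes for all time if it vanishes initially. For $d=2$, we set $\curl_\Gamma U=0$.

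Let $\eta$ be the Lagrangian flow of $u^+$. If $u^+$ is bounded on the interface, then $\eta(\cdot,T)$ is defined on $\Gamma(t_0)$ as a limit. We say that a {\it splash} occurs at time $T$ if this map is not injective. This includes multiple contacts and splats.

We next describe the motions of the water which we shall realize.

\begin{definition}[Collision]\label{def_coll}
A collision is a solution $(u^+,p^+)$ of \eqref{bulk} for $0\le t<T$, in smooth domains $\Op(t)$ moving with the fluid, which has the following properties.
\begin{enumerate}
\item $\eta$ and $p^+\circ\eta$ are smooth on $\overline{\Op(0)}\times[0,T]$, and $\eta$ takes values in $\D$. The map $\eta(\cdot,T)$ identifies two boundary points and is otherwise injective.
\item In orthonormal coordinates $(y,z)\in\R^{d-1}\times\R$ centered at the contact point, the air near this point is $\{h_1(y,t)<z<h_2(y,t)\}$. Here $h_i$ and $\nabla h_i$ vanish at $(0,T)$, and $h=h_2-h_1$ satisfies $\p_th(0,T)<0$ and $\nabla^2h(0,T)>0$.
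\item $\int_{\Gamma(t)}p^+n\,dS=0$; equivalently, the center of mass of the water falls freely.
\item With $\Om(T)=\D\setminus\eta(\overline{\Op(0)},T)$, one of the following holds.
\begin{enumerate}
\item $\Om(T)$ is connected.
\item $d=2$, and $\Om(T)$ has two components, one on each side of the contact point. The line $z=0$ is vertical, and $\D$ and the flow are symmetric about it. The area of the air on either side of the segment $\{y=0,\ h_1<z<h_2\}$ has zero time derivative at $t=T$.
\end{enumerate}
\end{enumerate}
The collision is {\rm analytic} if $\eta$ and $p^+\circ\eta$ are real analytic on $\Gamma(0)\times[0,T]$.
\end{definition}

\begin{remark}\label{rem_ex}
Two round drops in free fall, with constant pressure, which meet at nonzero normal speed form an analytic collision. Any smooth one-fluid splash with $p^+=\sigma H$ satisfies {\rm(3)}, so it is a collision if its geometry is as described above. More generally, any smooth family of immersed domains, each component of constant volume, carries a potential flow, found by solving the Neumann problem. This gives collisions with connected water in both dimensions. Case {\rm(4b)} is included in order to cover the planar geometry of \cite{CS2}, in which the splash encloses a pocket of air.
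\end{remark}

\section{The main results}\label{sec_main}

\begin{theorem}[Smooth splash singularities exist]\label{thm1}
Every collision is, on some interval $[t_0,T)$, the water of a two-fluid flow with the following properties. The air velocity and pressure are continuous up to the boundary for $t<T$, the conditions \eqref{jump} hold at every point, and the energy
\begin{equation}\label{energy}
\int_\D\rho\Big(\frac{|u|^2}2+gx_d\Big)dx+\sigma|\Gamma(t)|
\end{equation}
is independent of $t$.
\end{theorem}

\begin{theorem}[Splash singularities for every exponent below $1/2$]\label{thm2}
Let $0<\alpha<1/2$. Every collision is, on some interval $[t_0,T)$, the water of a two-fluid flow with
$$\int_{t_0}^T\|u^-(\cdot,t)\|_{C^\alpha}\,dt<\infty\,.$$
\end{theorem}

In both theorems, $U\circ\eta$ is smooth up to time $T$ and $\curl_\Gamma U=0$. {\it If the collision is analytic, both flows are classical near the interface.}

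\begin{theorem}[No splash singularity at the exponent $1/2$]\label{thm3}
Suppose that a two-fluid flow on $[t_0,T)$ satisfies
\begin{equation}\label{bounds}
\sup_{t<T}\Big(\|u^+\|_{W^{2,\infty}(\Gamma(t))}+\|n\|_{W^{2,\infty}(\Gamma(t))}+\|H\|_{W^{2,\infty}(\Gamma(t))}+\|\curl_\Gamma U\|\Big)<\infty\,.
\end{equation}
Suppose also that, for almost every $t$, we have $u^\pm=v^\pm+w^\pm$ in $\Omega^\pm(t)$, where
\begin{equation}\label{half}
\curl w^\pm=0\,,\qquad [v^\pm]_{1/2}+\|w^\pm\|\le K(t)\,,\qquad K\in L^1(t_0,T)\,.
\end{equation}
Then no splash occurs at time $T$. The same holds with $\|\nabla v^\pm\|_{L^{d+1}}$ in place of $[v^\pm]_{1/2}$.
\end{theorem}

For $d=2$, \eqref{bounds} is the regularity hypothesis of \cite{CS2}. The flows of Theorem \ref{thm2} satisfy \eqref{bounds}, and they satisfy \eqref{half} with $\alpha$ in place of $1/2$. Hence the exponent in Theorem \ref{thm3} is sharp, even among flows which are classical near the interface.

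\begin{corollary}\label{cor}
Consider a solution of \eqref{euler} which is smooth for $t<T$, satisfies \eqref{bounds}, and has $\dist(\Gamma(t),\p\D)$ bounded below. If $d=3$, assume that the vorticities $\omega^\pm$ are initially tangent to $\p\Omega^\pm$. If a splash occurs at time $T$, then $\sum_\pm\int_{t_0}^T\|\omega^\pm\|_{L^{d+1}}\,dt=\infty$.
\end{corollary}

\begin{remark}
The air in Theorems \ref{thm1} and \ref{thm2} is a weak solution, and its initial velocity is produced by the construction. We do not obtain the two conclusions for the same flow: as in \cite{CL}, Theorem \ref{thm2} gives no uniform bound on the energy. By Corollary \ref{cor}, classical air is impossible in the plane, and also in irrotational three-dimensional flow. We do not decide whether a classical three-dimensional flow can splash through a simultaneous blow-up of its vorticity.
\end{remark}

\section{Evolution equations on $\Gamma$ for the air velocity and its tangential derivative}\label{sec_trace}

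In this section and the next, we assume \eqref{bounds}, and constants are uniform for $t<T$. Set $\kappa=\rho^+/\rho^-$ and $m=U-\kappa u^+$. We subtract the tangential part of the water equation from \eqref{trace}. Since $U-u^+$ is tangent to $\Gamma(t)$, this gives
\begin{equation}\label{meq}
(D_tm)^\top=\frac\sigma{\rho^-}\nabla_\Gamma H+(\kappa-1)ge_d^\top-\kappa\big((U-u^+)\cdot\nabla_\Gamma u^+\big)^\top\,.
\end{equation}

\begin{lemma}\label{lem_U}
$U$ and $D_tn$ are bounded.
\end{lemma}

\begin{proof}
Along the flow of $u^+$, the normal changes at the bounded rate $-(\nabla_\Gamma u^+)^Tn$. Hence $|D_tn|\le C(1+|U|)$. Moreover, $m\cdot n=(1-\kappa)u^+\cdot n$ is bounded, so $|U|\le|m^\top|+C$. By \eqref{meq},
$$\tfrac12D_t|m^\top|^2=m^\top\cdot D_tm-(m\cdot n)\,m^\top\cdot D_tn\le C(1+|m^\top|^2)\,,$$
and Gronwall's inequality applies.
\end{proof}

The tangential derivative of $U$ may blow up, but only by compression.

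\begin{lemma}\label{lem_one}
There is $r_0>0$ such that, for $x,x'\in\Gamma(t)$ at intrinsic distance at most $r_0$,
\begin{equation}\label{onesided}
\big(U(x,t)-U(x',t)\big)\cdot(x-x')\le C|x-x'|^2\,.
\end{equation}
\end{lemma}

\begin{proof}
{\it Step 1. The equation in a chart.} The curvature, the velocity $u^+$, and the rate of change of the normal are bounded. Hence the sheet of the interface through any given point is a graph $z=h(y,t)$ of small slope, over a ball and a time interval of uniform size. By \eqref{bounds}, $h$ is bounded in $W^{3,\infty}$, while $u^+$, $H$ and $h_t=u^+_z-u^+_y\cdot\nabla h$ are bounded in $W^{2,\infty}$. Here the subscripts $y$ and $z$ denote components.

Let $F_i=\p_i(y,h)$, $G_{ij}=F_i\cdot F_j$ and $\vartheta_i=m\cdot F_i$. Since $U_z=h_t+U_y\cdot\nabla h$, we have $U_y=G^{-1}\vartheta+b$, with $b$ bounded in $W^{2,\infty}$. In the chart, $D_t=\p_t+U_y\cdot\nabla$, and
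$$D_t\vartheta_i=(D_tm)^\top\cdot F_i+m_z\,(\p_ih_t+U_y\cdot\nabla\p_ih)\,.$$
By \eqref{meq}, the right-hand side is a quadratic polynomial in $\vartheta$ whose coefficients are bounded in $W^{1,\infty}$.

\smallskip\noindent
{\it Step 2. A Riccati inequality.} Let $B=\nabla\vartheta$. Since $\vartheta$ is bounded, differentiation gives
$$D_tB=-BG^{-1}B+B\,O(1)+O(1)\,B+O(1)\,.$$
The bound on $\curl_\Gamma U$ gives $B-B^T=O(1)$. Along a trajectory, let $\lambda(t)$ be the largest eigenvalue of the symmetric part of $B$, and let $e$ be a unit eigenvector. Both $Be$ and $B^Te$ equal $\lambda e+O(1)$. Therefore $\lambda'\le C-c\lambda^2$ for almost every $t$.

By Lemma \ref{lem_U}, a trajectory can be followed backward in one chart either for a uniform time or until $t=t_0$. In both cases, $\lambda\le C$. It follows that $\xi\cdot\nabla_\xi U\le C$ for every unit tangent vector $\xi$.

\smallskip\noindent
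{\it Step 3. Integration.} Let $\gamma$ be a shortest unit-speed geodesic from $x'$ to $x$, of length $\ell$. Then $(U\cdot\gamma')'=\gamma'\cdot\nabla_{\gamma'}U+U\cdot\gamma''\le C$. We integrate this inequality and use $\gamma'=(x-x')/\ell+O(\ell)$ and $\ell\le C|x-x'|$.
\end{proof}

\section{The volume of the gap near an assumed splash}\label{sec_gap}

\begin{proposition}\label{prop_gap}
Under the hypotheses of Theorem \ref{thm3}, the following is impossible: for $t$ near $T$, two sheets of $\Gamma(t)$ are graphs over a fixed ball, only one fluid lies between them, and as $t\to T$ both converge to graphs tangent to the coordinate plane at the origin.
\end{proposition}

\begin{proof}
Suppose that it happens. Let $\mathcal G(t)$ be the region between the sheets, and let $u$ be the velocity there. The trace of $u$ on the lower sheet is bounded and satisfies \eqref{onesided}. This follows from Section \ref{sec_trace} for the air and from \eqref{bounds} for the water.

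\smallskip\noindent
{\it Step 1. A moving frame.} There is a trajectory $a(t)$ of $u$ on the lower sheet with $a(t)\to0$ as $t\to T$. It is obtained as a limit of backward trajectories issued above the center of the ball at times tending to $T$. Let $P(t)$ be the orthogonal projection onto the tangent plane at $a(t)$, so that $|P'|\le C$.

At each time we use coordinates $(y,z)$ centered at $a(t)$, with $y$ in this tangent plane. The sheets are graphs $h_1<h_2$ over a fixed ball, with bounded second derivatives, and $h_1(0)=0$, $\nabla h_1(0)=0$. The function $h=h_2-h_1$ is positive, so Taylor's formula gives $|\nabla h|^2\le Ch$ on a smaller ball. Thus $\sqrt h$ has a uniform Lipschitz constant $L$ there. Moreover, $h(0,t)\to0$.

We can therefore choose $s$, as close to $T$ as we like, such that
$$M:=h(0,s)=\max_{s\le t<T}h(0,t)\,.$$
Let $r=\ep\sqrt M$, where $\ep\le\min(1,1/(2L))$ will be fixed below, and take $s$ so late that $M\le r$. For $|y|\le r$ and $t\ge s$,
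\begin{equation}\label{neck}
h\le4M\,,\qquad|\nabla h_1|+|\nabla h_2|\le C\sqrt M\,,\qquad h(y,s)\ge M/4\,.
\end{equation}
Let $\zeta$ be smooth and nonincreasing, equal to $1$ on $[0,1/4]$ and to $0$ on $[1,\infty)$. Define
$$\psi=\zeta\big(|P(x-a)|^2/r^2\big)=\zeta(|y|^2/r^2)\,,\qquad I(t)=\int_{\mathcal G(t)}\psi\,dx\,.$$
With constants independent of $\ep$ and $s$,
$$I(s)\ge c_1Mr^{d-1}\,,\qquad\limsup_{t\to T}I(t)\le CL^2\ep^2Mr^{d-1}\,.$$
We fix $\ep$ so that $CL^2\ep^2\le c_1/2$. From now on, constants may depend on $\ep$.

\smallskip\noindent
{\it Step 2. The flux out of the gap.} Since $\mathcal G(t)$ is transported by $u$,
$$I'=\int_{\mathcal G}\frac{\zeta'}{r^2}\Big[2y\cdot\big(u_y(x)-u_y(a)\big)+(x-a)\cdot P'(x-a)\Big]dx\,.$$
We have $|x-a|\le Cr$ on the support. By \eqref{onesided} and $|h_1|\le C|y|^2$, we also have $y\cdot(u_y(y,h_1)-u_y(a))\le Cr^2$. Since $\zeta'\le0$,
$$I'\ge-CMr^{d-1}+\mathcal J(u)\,,\qquad\mathcal J(u)=\int\!\!\int_{h_1}^{h_2}\big(u_y(y,z)-u_y(y,h_1)\big)\cdot\nabla\psi\,dz\,dy\,.$$
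Write $u=v+w$ as in \eqref{half}. By \eqref{neck},
$$|\mathcal J(v)|\le C[v]_{1/2}\sqrt M\,r^{-1}Mr^{d-1}\le CKMr^{d-1}\,.$$
Under the alternative hypothesis, we use $|\mathcal J(v)|\le CMr^{-1}\int_{\mathcal G\cap\{|y|\le r\}}|\p_zv|$. This region has volume at most $CM^{(d+1)/2}$, so H\"older's inequality gives the same bound.

In the same region, $w=\nabla\Phi$. Set $\tilde\Phi(y,z)=\Phi(y,z)-\Phi(y,h_1(y))$, so that $|\tilde\Phi|\le4KM$. Integrating by parts in $y$,
$$\mathcal J(w)=-\int\!\!\int_{h_1}^{h_2}\tilde\Phi\,\Delta\psi\,dz\,dy-\int\tilde\Phi(y,h_2)\nabla h_2\cdot\nabla\psi\,dy+\int h\,w_z(y,h_1)\nabla h_1\cdot\nabla\psi\,dy\,.$$
By \eqref{neck}, each term is at most $CKMr^{d-1}$ in size. Hence $I'\ge-C(1+K)Mr^{d-1}$. Integration gives $c_1/2\le C\int_s^T(1+K)\,dt$, which is false for $s$ close to $T$.
\end{proof}

\section{A mean flow for the air}\label{sec_mean}

We now fix a collision. In the air we use the pressure $q=p^-/\rho^-+gx_d$, whose required value on $\Gamma(t)$ is
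$$Q_0=(p^+-\sigma H)/\rho^-+gx_d\,.$$
A function is called {\it flat} if it vanishes to infinite order on the interface.

\begin{proposition}\label{prop_mean}
For $t_0$ close to $T$, there are a velocity $\bar u$, a pressure $\bar q$ and a symmetric tensor $\bar R$, smooth on the closed air region for $t_0\le t<T$ and zero near $\p\D$, such that
\begin{equation}\label{ER}
\p_t\bar u+\div(\bar u\otimes\bar u+\bar R)+\nabla\bar q=0\,,\qquad\div\bar u=0\,.
\end{equation}
On $\Gamma(t)$, we have $\bar u\cdot n=u^+\cdot n$, $\bar q=Q_0$ and $\curl_\Gamma\bar u=0$, and $\bar u\circ\eta$ is smooth up to $T$. The tensor $\bar R$ is flat, and for all $k\ge0$,
\begin{equation}\label{meanbounds}
|\p_{x,t}^k\bar u|\le C_k\tau^{-1/2-k}\,,\qquad|\p^k_{x,t}\bar R|\le C_k\tau^{-1-k}\,,\qquad\int_{\Om(t)}\big(|\bar u|^2+|\bar R|\big)dx\le C\,.
\end{equation}
For an analytic collision, $\bar R=0$ within a distance $2c_*\tau$ of $\Gamma(t)$, for some $c_*>0$.
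\end{proposition}

\begin{proof}
We solve the linear system
\begin{equation}\label{lin}
\p_tu+\div\Pi=0\,,\qquad\div u=0\,,\qquad\Pi=\Pi^T\,,
\end{equation}
and at the end we set $\bar R=\bar\Pi-\bar u\otimes\bar u-\bar qI$.

\smallskip\noindent
{\it Step 1. A solution in a collar.} We work in a two-sided normal collar of $\Gamma(t)$, of fixed width, regarded as an immersed manifold. Near the contact point it covers space twice, once for each sheet. Everything in this step is smooth up to $t=T$.

Let $V=u^+\cdot n$. By the method of characteristics, the Hamilton--Jacobi equation on $\Gamma(t)$
$$(\p_t+Vn\cdot\nabla)\phi+\tfrac12|\nabla_\Gamma\phi|^2-\tfrac12V^2+Q_0=0\,,\qquad\phi(\cdot,T)=0\,,$$
has a smooth solution for $t$ near $T$. Laplace's equation determines all normal derivatives of a function with Cauchy data $\Phi=\phi$, $\p_n\Phi=V$. By Borel's lemma, there is a smooth $\Phi$ with these data for which $\Delta\Phi$ is flat. The function $Q=-\p_t\Phi-\frac12|\nabla\Phi|^2$ then equals $Q_0$ on $\Gamma(t)$.

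A flat function is the divergence of a flat vector field, and a flat vector field $F$ is the divergence of a flat symmetric tensor. Indeed, after a partition of unity we may work above a graph $z=h(y,t)$ and integrate in $z$. For the second assertion, take
$$\Sigma_{yy}=0\,,\qquad\Sigma_{yz}=\int_h^zF_y\,dz'\,,\qquad\Sigma_{zz}=\int_h^z(F_z-\div_y\Sigma_{yz})\,dz'\,.$$
We thus obtain a solution $(u^c,\Pi^c)$ of \eqref{lin} in a thinner collar, for which $u^c-\nabla\Phi$ and $\Pi^c-u^c\otimes u^c-QI$ are flat. In the analytic case, the Cauchy--Kovalevskaya theorem gives $\Delta\Phi=0$, and both corrections are zero.

\smallskip\noindent
{\it Step 2. Gluing across the gap.} On a small box around the contact point, Step 1 gives two solutions $(u_i,\Pi_i)$ with pressures $Q_i$, one for each sheet $z=h_i$. Let $\mathbf e$ be the unit vector in the direction $y_1$. Let $\mathcal B\Psi=\nabla^\perp\otimes\nabla^\perp\Psi$ for scalar $\Psi$ when $d=2$, and $\mathcal B\Psi=\curl(\curl\Psi)^T$ for symmetric $\Psi$ when $d=3$. For any antisymmetric matrix field $\Xi$, the pair
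$$\mathcal L(\Xi,\Psi)=\Big(\p_{y_1}\div\Xi\,,\ -\p_t(\mathbf e\otimes\div\Xi+\div\Xi\otimes\mathbf e)+\mathcal B\Psi\Big)$$
solves \eqref{lin}.

We claim that $(u_2-u_1,\Pi_2-\Pi_1)=\mathcal L(\Xi,\Psi)$ for smooth potentials which are $O(|y|^2+z^2)$. Write $u_2-u_1=\div\Xi'$, with $\Xi'$ antisymmetric and zero at the origin, and let $\Xi=\int_0^{y_1}\Xi'\,dy_1$. The part of $\Pi_2-\Pi_1$ which remains is symmetric and divergence-free. By the Airy and Beltrami representations on a box, it equals $\mathcal B\Psi$. We subtract from $\Psi$ its affine Taylor polynomial in $(y,z)$, and the claim follows.

Let $\chi$ be a smooth function of $(z-h_1)/h$, equal to $0$ below $1/3$ and to $1$ above $2/3$. In the gap, define
$$(\bar u,\bar\Pi)=(u_1,\Pi_1)+\mathcal L(\chi\Xi,\chi\Psi)\,,\qquad\bar q=Q_1+\chi(Q_2-Q_1)\,.$$
This solves \eqref{lin}, and it agrees with the collar solutions in the lower and upper thirds of the gap.

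Let $\varrho=\tau+|y|^2$. By Definition \ref{def_coll}(2), in the gap we have $h\approx\varrho$, $|z|\lesssim\varrho$ and $|\nabla h_i|\lesssim\varrho^{1/2}$. Write $f\in\Sy^m$ if
$$|\p_y^a\p_z^b\p_t^cf|\lesssim\varrho^{\,m-|a|/2-b-c}\qquad\text{for all }a,b,c\,.$$
Then $h$, $z-h_1$, $\Xi$ and $\Psi$ belong to $\Sy^1$. Hence $1/h\in\Sy^{-1}$ and $\chi\in\Sy^0$. It follows that $\bar u\in\Sy^{-1/2}$ and $\bar\Pi\in\Sy^{-1}$. Since the gap has thickness comparable to $\varrho$, this gives \eqref{meanbounds} there.

\smallskip\noindent
{\it Step 3. Extension to the rest of the air in case {\rm(4a)}.} For $t$ near $T$, Steps 1 and 2 define $(\bar u,\bar\Pi,\bar q)$ at all points of the air within a fixed distance of $\Gamma(T)$. We multiply by a fixed cut-off which equals $1$ near $\Gamma(T)$. The resulting errors in \eqref{lin} are smooth up to time $T$, and they are supported in a smooth connected domain $G\Subset\Om(T)$. For $t$ near $T$, we also have $G\Subset\Om(t)$.

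We use two standard facts. A function in $C_c^\infty(G)$ with mean zero is the divergence of a field in $C_c^\infty(G)$ \cite[Section III.3]{Ga}. A field in $C_c^\infty(G)$ with zero resultant and zero torque is the divergence of a symmetric tensor in $C_c^\infty(G)$ \cite{IO,EPP}. In both cases, the solution can be taken to depend smoothly on a parameter.

The volume of the air is constant, so $\div\bar u$ has mean zero. We correct $\bar u$ in $G$ to make it divergence-free. Together with $u^+$, it now forms a divergence-free field which vanishes near $\p\D$. Hence $\int_{\Om}\bar u=-\int_{\Op}u^+$. Let $F=\p_t\bar u+\div\bar\Pi$. By Definition \ref{def_coll}(3) and the identity $\int_\Gamma Hn\,dS=0$,
$$\int_GF\,dx=\frac d{dt}\int_{\Om(t)}\bar u\,dx-\int_{\Gamma(t)}Q_0\,n\,dS=g|\Op|e_d-g|\Op|e_d=0\,.$$
Next, choose divergence-free fields $\xi_l\in C_c^\infty(G)$ whose angular momenta form a basis. Adding $\sum c_l(t)\xi_l$ to $\bar u$ adds $\sum c_l'\xi_l$ to $F$. This keeps the resultant zero and, for suitable $c_l$, cancels the torque. We then remove $F$ by correcting $\bar\Pi$ in $G$.

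\smallskip\noindent
{\it Step 4. The extension in case {\rm(4b)}.} Now $G$ has two components $G_1$ and $G_2$. The computations of Step 3 show that their mass defects sum to zero, as do their resultants. We cancel the defects of $G_1$ by sending mass and momentum through the gap. We take the collar solution and the cut-off to be symmetric about $z=0$.

The flux of $\bar u$ through the segment $y=0$ is $O(\tau^{1/2})$. By the hypothesis on the areas, the smooth function $\int_{G_1}\div\bar u$ therefore vanishes at $t=T$. Add $m(t)y$ to the scalar entry of $\Xi$, and add to $\Psi$ the quadratic form in $(y,z)$ which leaves $\mathcal L(\Xi,\Psi)$ unchanged. The glued solution is unchanged near the sheets, while its flux through each cross-section of the gap changes by $\pm m(t)$. We choose $m$ to cancel the mass defect. Since $m(T)=0$, the potentials remain in $\Sy^1$.

After correcting the divergence in each $G_i$, we average $(\bar u,\bar\Pi)$ with its mirror image. The $z$-component of each resultant then vanishes. Finally, add $\mathcal L(0,\chi c(t)z)$, averaged with its mirror image. This term vanishes near the sheets, and it changes the flux of $y$-momentum through each cross-section by $c(t)$. We choose $c$ to cancel the remaining component, and note that $c(t)z\in\Sy^1$. Step 3 now applies in each $G_i$ separately.
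\end{proof}

\section{Replacing a stress by oscillations}\label{sec_osc}

\subsection{The turbulent region and the building blocks}
Let $\OO=\{(x,t):t_0\le t<T,\ x\in\Om(t)\}$. In the analytic case, we keep only the points with $\dist(x,\Gamma(t))>c_*\tau$. Let $\delta$ be the regularized distance to $(\R^d\times[t_0,\infty))\setminus\OO$, as in \cite[Chapter VI]{Ste}. It is Lipschitz and comparable to the distance, and in $\OO$ it is smooth with $|\p_{x,t}^k\delta|\le C_k\delta^{1-k}$. We keep $\delta$ fixed when $t_0$ is later increased. The extension of $\bar R$ by zero outside $\OO$ is smooth for $t<T$. Hence \eqref{meanbounds} and Taylor's formula give
\begin{equation}\label{flat}
|\bar R|+|\p_{x,t}\bar R|\le C_m\tau^{-2}(\delta/\tau)^m\qquad\text{for every }m\,.
\end{equation}

We shall use two local formulas. First, let $k$ be a unit vector and let $b(x)\perp k$. Set
\begin{equation}\label{pot}
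\psi=i\lambda^{-3}\div\big[(b\otimes k-k\otimes b)e^{i\lambda k\cdot x}\big]\,,\qquad Z=\nabla\psi+\nabla\psi^T\,,\qquad w=\div Z=\Delta\psi\,.
\end{equation}
Then $\div\psi=0$, so that $\div w=\div\div Z=0$. Moreover, $w=be^{i\lambda k\cdot x}$ up to {\it lower-order terms}, that is, terms in which derivatives fall on the amplitude, each with a factor $\lambda^{-1}$.

Second, for symmetric $\Theta$, the symmetric tensor
\begin{equation}\label{Lop}
\Delta\Theta-\nabla\div\Theta-(\nabla\div\Theta)^T+(\div\div\Theta)I
\end{equation}
is divergence-free. If $B(x)$ is symmetric, $\xi\ne0$ and $B\xi=0$, take $\Theta=-\lambda^{-2}|\xi|^{-2}Be^{i\lambda\xi\cdot x}$. This shows that $Be^{i\lambda\xi\cdot x}$ is a divergence-free symmetric tensor up to lower-order terms. Neither formula enlarges supports.

Let $\K$ consist of three unit vectors at angles $0,\pi/3,2\pi/3$ if $d=2$, and of the six vectors $(e_i\pm e_j)/\sqrt2$, $i<j$, if $d=3$. Each of the families $\{k\otimes k\}$ and $\{I-k\otimes k\}$ is a basis of the symmetric matrices in which $I$ has positive coordinates. Hence there are $c_0>0$ and smooth functions $\gamma_k$, $\tilde\gamma_k$ such that
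\begin{equation}\label{geom}
B=\sum_{k\in\K}\gamma_k(B)^2\,k\otimes k=\frac12\sum_{k\in\K}\tilde\gamma_k(B)^2\,(I-k\otimes k)\qquad\text{for }|B-I|\le c_0\,.
\end{equation}

\subsection{Removing a stress of rank one}

\begin{lemma}\label{lem_nash}
Let $u$ be smooth in $\OO$, let $a$ be smooth with compact support in the interior of $\OO$, let $\xi$ be a unit vector, and let $\ep>0$. There is a smooth solution $(w,\Pi)$ of \eqref{lin}, supported in $\spt a$, with
$$|w|\le C|a|+\ep\,,\qquad\big|\Pi-u\otimes w-w\otimes u-w\otimes w+a^2\xi\otimes\xi\big|\le\ep\,.$$
The constant $C$ depends only on $d$.
\end{lemma}

\begin{proof}
Fix a unit vector $k\perp\xi$. Take a finite partition $\sum_{j\ge1}\chi_j^2=1$ on $\spt a$, with overlap bounded in terms of $d$. We take it so fine that $u$ is within $\ep'$ of a constant $u_j$ on $\spt\chi_j$. By \eqref{pot}, there are divergence-free fields
$$w_j=\div Z_j=\sqrt2\,a\chi_j\,\xi\cos\big(j\lambda k\cdot(x-u_jt)\big)+O(\lambda^{-1})\,,$$
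with $(\p_t+u_j\cdot\nabla)Z_j=O(\lambda^{-1})$. The tensor
$$\Pi_j=u_j\otimes w_j+w_j\otimes u_j-(\p_t+u_j\cdot\nabla)Z_j$$
satisfies $\p_tw_j+\div\Pi_j=0$. Let $w=\sum w_j$. Up to $O(\lambda^{-1})$, the tensor $w\otimes w-a^2\xi\otimes\xi$ is a sum of multiples of $\xi\otimes\xi$ with spatial frequencies $m\lambda k$, $m\ne0$. By \eqref{Lop}, it is within $O(\lambda^{-1})$ of a divergence-free symmetric tensor $\Pi_0$. We set $\Pi=\sum_{j\ge0}\Pi_j$, and choose first $\ep'$ small and then $\lambda$ large.
\end{proof}

\subsection{Matching a stress to high order}
Let $1\le\mu\le\lambda$. We write $f\in\A(B)$ if $\|\nabla^mf\|\le C_mB\mu^m$ for all $m$. We write $f\in\W(B)$ if $f$ is a sum of at most $C$ terms $ae^{i\lambda\xi\cdot x}$, with $a\in\A(B)$ and $1/C\le|\xi|\le C$.

\begin{lemma}\label{lem_wave}
Fix an integer $N$. Let $A>0$ and $r\ge1/\mu$, and let $S\in\A(A^2)$ be symmetric and supported in $\{\delta(\cdot,t)\ge r\}$. There is a symmetric $Z\in\W(A/\lambda)$ with $\div\div Z=0$ such that $w=\div Z\in\W(A)$ satisfies
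\begin{equation}\label{wave}
w\otimes w=S+\varpi I+\Pi_0+X+Y\,,
\end{equation}
where $\varpi$ is a scalar, $\div\Pi_0=0$, and
$$X\in\W\big(A^2(\mu/\lambda)^{1/2}\big)\,,\qquad Y\in\A\big(A^2(\mu/\lambda)^N\big)\,.$$
All these fields are supported in $\{\delta(\cdot,t)\ge r/2\}$.

Suppose that the data depend smoothly on $t$, with $\p_tS\in\A(\beta A^2)$ and $\mu+|\lambda'|+|A'|/A+|r'|/r\le\beta$. Then the time derivatives of $Z,w,X,Y$ lie in the same classes, with the bounds multiplied by $\beta$. All constants depend only on $N$, $\OO$ and the constants in the hypotheses.
\end{lemma}

\begin{proof}
For $k\in\K$, fix a unit vector $k^\perp\perp k$. Set $b_k(x)=k^\perp\cos(k\cdot x)$ if $d=2$, and $b_k(x)=k^\perp\cos(k\cdot x)+k\times k^\perp\sin(k\cdot x)$ if $d=3$. For constants $c_k$, the field $W=\sum c_kb_k$ is a steady Euler flow. Indeed, $\Delta W=-W$ for $d=2$, and $\curl W=-W$ for $d=3$. Thus the Fourier coefficient of $W\otimes W$ at a frequency $\xi\ne0$ is a multiple of $I$ plus a matrix which annihilates $\xi$. The coefficient at $\xi=0$ is $\frac12\sum c_k^2(I-k\otimes k)$.

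Choose cut-offs $\chi_0,\dots,\chi_{N-1}$ which are functions of $\delta/r$ and are supported in $\{\delta\ge r/2\}$. We require that $\chi_0=1$ on $\{\delta\ge r\}$ and $\chi_{i+1}=1$ on $\spt\chi_i$. They belong to $\A(1)$. With $C_*$ large, we apply \eqref{pot} to each mode of
$$C_*A\,\chi_0\sum_{k\in\K}\tilde\gamma_k\Big(I+\frac S{C_*^2A^2}\Big)\,b_k(\lambda x)\,.$$
By \eqref{geom} and \eqref{Lop}, the resulting field $w^0$ satisfies
$$w^0\otimes w^0=S+\varpi^0I+\Pi^0_0+X^0-S^1\,,$$
where $\div\Pi_0^0=0$, $X^0\in\W(A^2\mu/\lambda)$, and $S^1\in\A(A^2\mu/\lambda)$ is supported in $\spt\chi_0$.

We repeat this for $i=1,\dots,N-1$, with stress $S^i$, amplitude $A(\mu/\lambda)^{i/2}$, cut-off $\chi_i$ and frequency $2^i\lambda$. Let $w=\sum w^i$ and $Y=-S^N$. A product of two different fields $w^i$ has only frequencies of size at least $\lambda$, so it belongs to $\W(A^2(\mu/\lambda)^{1/2})$. This proves \eqref{wave}. The last statement follows by differentiating the formulas. A derivative of a phase contributes a factor $O(|\lambda'|)$, since $\D$ is bounded.
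\end{proof}

\section{Short bursts which leave the interface undisturbed}\label{sec_burst}

\subsection{Shielded stresses}
A symmetric tensor $S$ is {\it shielded} in a given set if $\div\div S=\Delta\pi$, where both $S$ and $\pi$ are supported in that set. Plancherel's theorem then gives $\|\pi\|_{L^2}\le C\|S\|_{L^2}$. The tensors $Z$ of Lemma \ref{lem_wave}, and their time derivatives, are shielded with $\pi=0$.

Let $J$ be a radial mollifier in space, of radius comparable to $1/\mu$. By Newton's theorem, the Dirac mass minus $J$ is the Laplacian of an integrable function supported in the same ball. Therefore, for every smooth, compactly supported symmetric tensor $X$,
\begin{equation}\label{newton}
X-J*X\ \text{ is shielded in the $C/\mu$-neighborhood of }\spt X\,.
\end{equation}
The remainder $J*X$ is very small when $X$ oscillates, since integration by parts gives
\begin{equation}\label{ibp}
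\big\|J*(ae^{i\lambda\xi\cdot x})\big\|\lesssim\lambda^{-N}\sum_{m\le N}\mu^{N-m}\|\nabla^ma\|\,,\qquad|\xi|\approx1\,.
\end{equation}

Let $\theta$ be a smooth cut-off, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. For $j\ge0$, set
$$\La_j(t)=\tau^{-10\cdot300^j}\,,\qquad\chi_j=\theta(\La_j\delta)\,.$$
For $t_0$ close to $T$, all the $\La_j$ are as large as we please, and $|\La_j'|\le\La_j^2$.

\begin{definition}
Write $\La=\La_j$. A flow of stage $j$ is a smooth solution $(u,q,S,E)$ in $\OO$ of
\begin{equation}\label{stage}
\p_tu+\div\big(u\otimes u+S+E+(1-\chi_j)\bar R\big)+\nabla q=0\,,\qquad\div u=0\,,
\end{equation}
with $S$ and $E$ symmetric, which has the following properties. The fields $u-\bar u$, $q-\bar q$ and $E$ are supported in $\{\delta\ge1/\La\}$, and $S$ is shielded in this set. At every time, for $0\le m\le10^4$,
\begin{equation}\label{ind}
\|\nabla^mu\|\le\La^{m+1}\,,\qquad\|\p_tu\|+\|S\|+\|\nabla S\|+\|\p_{x,t}E\|\le\La\,,\qquad\|E\|\le\La^{-32}\,.
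\end{equation}
\end{definition}

Below, we write $a\odot b=a\otimes b+b\otimes a$.

\subsection{The first stage}
This is the only place where the restriction $\alpha<1/2$ is needed.

\begin{lemma}\label{lem_start}
Let $\alpha<1/2$. For $t_0$ close to $T$, there is a flow of stage $0$ with $\int_{t_0}^T\|u\|_{C^\alpha}\,dt<\infty$.
\end{lemma}

\begin{proof}
Choose $0<\ep<1/4$ with $\alpha(1+2\ep)<1/2$. Set
$$A=\tau^{-1/2}\,,\quad\mu=1/r=\tau^{-1-\ep}\,,\quad\lambda=\tau^{-1-2\ep}\,,\quad\beta=\tau^{-3}\,,\quad\chi_*=\theta(\delta/r)\,.$$
By \eqref{meanbounds}, Lemma \ref{lem_wave} applies to $\chi_*\bar R$; we take $N\ge322/\ep$. Let $J$ have radius $cr$ with $c$ small, and let $\tilde X=X+\bar u\odot w$. By \eqref{ER} and \eqref{wave}, equation \eqref{stage} holds for $u=\bar u+w$, $q=\bar q-\varpi$ and
$$S=-\p_tZ-(\tilde X-J*\tilde X)\,,\qquad E=(\chi_0-\chi_*)\bar R-J*\tilde X-Y\,.$$
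The conditions on supports hold, and $S$ is shielded by \eqref{newton}. By \eqref{flat} and \eqref{ibp}, $\|E\|\lesssim\tau^{321}$. We also have $\|\nabla^mu\|\lesssim A\lambda^m$, and the middle sum in \eqref{ind} is $O(\tau^{-5})$. Hence \eqref{ind} holds for small $\tau$. Finally,
$$\|u\|_{C^\alpha}\lesssim A\lambda^\alpha=\tau^{-1/2-\alpha(1+2\ep)}\,,$$
which is integrable.
\end{proof}

\subsection{The inductive step}

\begin{lemma}\label{lem_step}
Let $t_0$ be close to $T$, independently of $j$, and write $\La=\La_j$. For every flow $(u,q,S,E)$ of stage $j$, there is a flow $(u_+,q_+,S_+,E_+)$ of stage $j+1$ such that
\begin{align}
\int_{t_0}^T\big(\|u_+-u\|_{C^{1/2}}+\|S_+\|\big)\,dt&\le\int_{t_0}^T\La^{-1}dt\,,\label{step1}\\
\int_{t_0}^T\|u_+-u\|^2\,dt&\le C\int_{t_0}^T\big(\|S\|+\La^{-1}\big)\,dt\,.\label{step2}
\end{align}
\end{lemma}

\begin{proof}
Let $N=10^4$ and $\mu=\La^3$, and let $J$ have radius $1/\mu$. Implied constants are independent of $j$, $t$ and the given flow, so they are absorbed by one spare power of $\La$.

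Partition $[t_0,T)$ into intervals $\mathcal I=[t_k,t_{k+1})$, with $t_{k+1}=t_k+\La(t_k)^{-42}$. Since $1/\La$ is $1$-Lipschitz, $\La$ is constant on each $\mathcal I$ up to a factor close to $1$. In the interior of each $\mathcal I$, choose a smooth bump $\zeta(t)$ whose support has length comparable to $\La^{-102}|\mathcal I|$, with
\begin{equation}\label{burst}
\fint_{\mathcal I}\zeta^2=1\,,\quad\fint_{\mathcal I}|\zeta|\lesssim\La^{-51}\,,\quad\fint_{\mathcal I}|\zeta'|\lesssim\La^{93}\,,\quad|\zeta|\lesssim\La^{51}\,,\quad|\zeta'|\lesssim\La^{195}\,.
\end{equation}

\smallskip\noindent
{\it Step 1. Concentrating the shielded stress in time.} Let $\pi$ be the pressure which shields $S$. The field $f=\div J*S-\nabla J*\pi$ is divergence-free and compactly supported. By the $L^2$ bound for $\pi$, we have $f\in\A(\La\mu^{1+d/2})\subset\A(\La^9)$. Let $S_{\mathcal I}$, $\pi_{\mathcal I}$ and $f_{\mathcal I}$ be the time averages over $\mathcal I$ of $J*S$, $J*\pi$ and $f$. For $t\in\mathcal I$, define
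$$v(t)=\int_{t_k}^t(f-\zeta^2f_{\mathcal I})\,ds\,.$$
This field is divergence-free. It vanishes at each $t_k$, and $\p_tv=f$ near $t_k$, so it is smooth on $[t_0,T)$. Moreover,
$$v\in\A(\La^{-33})\,,\qquad\|\p_tv\|\lesssim\La^9(1+\zeta^2)\,.$$
Since $\div J*S=\p_tv+\zeta^2\div S_{\mathcal I}+\nabla(J*\pi-\zeta^2\pi_{\mathcal I})$, the velocity $u+v$ solves \eqref{stage} with pressure $q+J*\pi-\zeta^2\pi_{\mathcal I}$, and with $S+E$ replaced by
$$(S-J*S)+\zeta^2S_{\mathcal I}+E_1\,,\qquad E_1=E-u\odot v-v\otimes v\,.$$
By \eqref{ind},
$$\|E_1\|\lesssim\La^{-32}\,,\qquad\|\nabla E_1\|\lesssim\La\,,\qquad\|\p_tE_1\|\lesssim\La^{10}(1+\zeta^2)\,.$$

\smallskip\noindent
{\it Step 2. A weak permanent wave and a strong burst.} We apply Lemma \ref{lem_wave} twice, with $r=1/(2\La)$. Its condition on supports holds because mollification and time averaging change $\delta$ and $1/\La$ by only $O(\La^{-3})$. The first application is to $J*E_1$, with
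$$A_1=\La^{-16}\,,\qquad\lambda_1=\La^{28}\,,\qquad\beta=\La^{42}(1+\zeta^2)\,.$$
The second is to the time-independent tensor $S_{\mathcal I}$, with all parameters frozen at $t_k$, and with
$$A_2^2=\fint_{\mathcal I}\|S\|+\La^{-2}\lesssim\La\,,\qquad\lambda_2=\La^{96}\,.$$
We label the outputs by the subscripts $1$ and $2$, and set
\begin{align*}
u_+&=u+v+w_1+\zeta w_2\,,\\
q_+&=q+J*\pi-\zeta^2\pi_{\mathcal I}-\varpi_1-\zeta^2\varpi_2\,,\\
X&=X_1+\zeta^2X_2+(u+v)\odot(w_1+\zeta w_2)+\zeta\,w_1\odot w_2\,,\\
S_+&=(S-J*S)+(E_1-J*E_1)-(X-J*X)-\p_tZ_1-\zeta'Z_2\,,\\
E_+&=(\chi_{j+1}-\chi_j)\bar R-J*X-Y_1-\zeta^2Y_2\,.
\end{align*}
By Step 1 and \eqref{wave}, these fields solve \eqref{stage} at stage $j+1$. Apart from $(\chi_{j+1}-\chi_j)\bar R$, every new term is supported in $\{\delta\ge1/(6\La)\}$. By \eqref{newton}, $S_+$ is shielded in this set. The conditions on supports therefore hold.

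\smallskip\noindent
{\it Step 3. Estimates in the mean.} We have $\|v\|_{C^{1/2}}\lesssim\La^{-31}$ and
$$\|w_1\|_{C^{1/2}}\lesssim A_1\lambda_1^{1/2}=\La^{-2}\,,\qquad\fint_{\mathcal I}\|\zeta w_2\|_{C^{1/2}}\lesssim\La^{-51+1/2+48}\le\La^{-2}\,.$$
For the terms of $S_+$, we have $\|S-J*S\|\lesssim\|\nabla S\|/\mu\le\La^{-2}$, $\|E_1\|\lesssim\La^{-32}$, and
$$\fint_{\mathcal I}\|X\|\lesssim\La^{-15}\,,\qquad\fint_{\mathcal I}\|\p_tZ_1\|\lesssim\La^{42-16-28}\,,\qquad\fint_{\mathcal I}\|\zeta'Z_2\|\lesssim\La^{93+1/2-96}\,.$$
All of these are $O(\La^{-2})$, and summing over the intervals gives \eqref{step1}. Similarly, $\fint_{\mathcal I}\|u_+-u\|^2\lesssim A_2^2$, which gives \eqref{step2}.

\smallskip\noindent
{\it Step 4. Estimates at every time.} Each term of $X$ has the form $ae^{i\lambda\xi\cdot x}$, with $\lambda=\lambda_1$ or $\lambda_2$, and
$$\|\nabla^ma\|\lesssim\La^{104}(\lambda/\La)^m\qquad(m\le N)\,.$$
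In the product $w_1\odot w_2$, we count $w_1$ as part of the amplitude. By \eqref{ibp}, $\|J*X\|\lesssim\La^{104-N}$, and the same bound holds for $Y_1$ and $\zeta^2Y_2$.

The function $\chi_{j+1}-\chi_j$ is supported where $\delta\le2/\La$, and its first derivatives are $O(1/\delta)$. Since $\La\ge\tau^{-10}$, \eqref{flat} shows that $(\chi_{j+1}-\chi_j)\bar R$ and its first derivatives are $O(\La^{-N})$. Therefore
$$\|E_+\|\le C\La^{-9896}\le\La^{-9600}=\La_{j+1}^{-32}\,.$$
Finally, \eqref{burst} and Lemma \ref{lem_wave} give $\|\nabla^mu_+\|\lesssim\La^{52+96m}$ for $m\le N$, and
$$\|\p_tu_+\|+\|S_+\|+\|\nabla S_+\|+\|\p_{x,t}E_+\|\lesssim\La^{250}\,.$$
The largest of these crude bounds is $|\zeta\zeta'|A_2^2\lesssim\La^{247}$. Since $\La_{j+1}=\La^{300}$, this proves \eqref{ind} at stage $j+1$.
\end{proof}

\section{Proof of the main theorems}\label{sec_proof}

For the two existence theorems, we use the following observation. Suppose that $u-\bar u$ and $q-\bar q$ are supported in $\overline\OO$, that $u-\bar u$ is divergence-free and is continuous on $\R^d$ for almost every $t$, and that
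\begin{equation}\label{diff}
\p_t(u-\bar u)+\div\big(u\otimes u-\bar u\otimes\bar u-\bar R\big)+\nabla(q-\bar q)=0\qquad\text{in }\R^d\times(t_0,T)\,,
\end{equation}
where all terms are extended by zero. Set $u^-=u$ and $p^-=\rho^-(q-gx_d)$. By Proposition \ref{prop_mean}, the water and the mean flow together satisfy \eqref{weak}, with the extra term $\rho^-\div\bar R$ on the left. Adding $\rho^-$ times \eqref{diff} gives \eqref{weak} itself.

The trace of $u^-$ is that of $\bar u$. It satisfies \eqref{trace}, because $\div\bar R=0$ on $\Gamma(t)$. We thus obtain a two-fluid flow. In the analytic case, $(u,q)=(\bar u,\bar q)$ within a distance $c_*\tau$ of $\Gamma(t)$, so the flow is classical near the interface.

\subsection{A splash with continuous velocity and conserved energy}
We prove Theorem \ref{thm1}. Fix a nonzero function $0\le b\in C_c^\infty(\Om(T))$, and take $t_0$ so large that $\spt b\times[t_0,T)\subset\OO$. In $\OO$, define
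$$\nu_0=\frac2{c_0}\big(|\bar R|^2+e^{-1/\delta}\big)^{1/2}+s(t)b(x)\,,\qquad\Sigma_0=\bar R+\nu_0I\,,\qquad q=\bar q-\nu_0\,.$$
By \eqref{meanbounds}, we can choose a smooth function $s(t)\ge0$ such that \eqref{energy} is constant when $|u^-|^2$ is replaced by $|\bar u|^2+\tr\Sigma_0$. Note that $\nu_0\to0$ at the lateral boundary of $\OO$.

Take cut-offs $0\le\psi_j\le1$ whose compact supports exhaust the interior of $\OO$, with $\psi_{j+1}=1$ on $\spt\psi_j$. Let $\nu_{j+1}=(1-\frac12\psi_j^2)\nu_j$ and $u_0=\bar u$. We construct smooth solutions of
$$\p_tu_j+\div(u_j\otimes u_j+\Sigma_j)+\nabla q=0\,,\quad\div u_j=0\,,\quad\Big|\frac{\Sigma_j}{\nu_j}-I\Big|\le c_0(1-2^{-j-1})\,.$$
Given $(u_j,\Sigma_j)$, formula \eqref{geom} gives
$$\tfrac12\psi_j^2\Sigma_j=\sum_{k\in\K}a_k^2\,k\otimes k\,,\qquad a_k=\psi_j(\nu_j/2)^{1/2}\gamma_k(\Sigma_j/\nu_j)\,.$$
We apply Lemma \ref{lem_nash} once for each $k$, each time adding $w$ to the current velocity $u$ and $\Pi$ to the current tensor $u\otimes u+\Sigma$. This gives $\Sigma_{j+1}=(1-\frac12\psi_j^2)\Sigma_j$, up to an arbitrarily small error supported in $\spt\psi_j$. Since $\nu_j$ has a positive minimum on that set, we can maintain the required inequality and also arrange that
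$$|u_{j+1}-u_j|\le C\nu_j^{1/2}\,1_{\spt\psi_j}\,.$$

After a point first enters $\spt\psi_j$, the value of $\nu_j$ there is halved at every later step. Hence $u_j\to u$ and $\Sigma_j\to0$ locally uniformly in the interior of $\OO$, with $|u_j-\bar u|^2+|\Sigma_j|\le C\nu_0$. It follows that $u$ and $q$ are continuous up to the lateral boundary, where they equal $\bar u$ and $\bar q$. Dominated convergence gives \eqref{diff}.

Finally, every compactly supported solution $(w,\Pi)$ of \eqref{lin} satisfies
$$\int\tr\Pi\,dx=\frac d{dt}\int x\cdot w\,dx=0\,.$$
Thus $\int(|u_j|^2+\tr\Sigma_j)\,dx$ is independent of $j$, and in the limit \eqref{energy} is constant on $(t_0,T)$. We finish by increasing $t_0$ slightly.\qed

\subsection{A splash for every exponent below $1/2$}
We prove Theorem \ref{thm2}. Lemmas \ref{lem_start} and \ref{lem_step} give flows $(u_j,q_j,S_j,E_j)$ of every stage on one interval $[t_0,T)$. By \eqref{step1}, the sequence $u_j-u_0$ converges in $L^1(t_0,T;C^{1/2}(\R^d))$. Let $u$ be the limit of $u_j$. Then $\int_{t_0}^T\|u\|_{C^\alpha}\,dt<\infty$, and $u-\bar u$ is continuous on $\R^d$ for almost every $t$.

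For $j\ge1$, estimates \eqref{step1} and \eqref{step2} give
$$\int_{t_0}^T\|u_{j+1}-u_j\|^2\,dt\le C\La_{j-1}(t_0)^{-1}\,.$$
Hence $u_j\to u$ in $L^2_{loc}([t_0,T);L^\infty)$. Moreover, $S_j+E_j\to0$ and $\chi_j\bar R\to\bar R$ in $L^1_{loc}([t_0,T);L^\infty)$. Subtracting \eqref{ER} from \eqref{stage}, we have on all of $\R^d$
$$\p_t(u_j-\bar u)+\div\big(u_j\otimes u_j-\bar u\otimes\bar u+S_j+E_j-\chi_j\bar R\big)+\nabla(q_j-\bar q)=0\,.$$
Thus $\nabla(q_j-\bar q)$ converges in distributions. The functions $q_j-\bar q$ are supported in the bounded set $\overline\OO$, so they converge as well. The limit satisfies \eqref{diff}.\qed

\subsection{A splash is not possible at the exponent $1/2$}
We prove Theorem \ref{thm3}. Suppose that a point, which we take as the origin, has more than one preimage under $\eta(\cdot,T)$. By \eqref{bounds}, the maps $\eta(\cdot,t)$ are uniformly bi-Lipschitz for the intrinsic distances, and intrinsic balls of a fixed radius are graphs. Hence there are finitely many preimages. For $t$ near $T$, a small ball around the origin meets only the corresponding sheets of $\Gamma(t)$.

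These sheets converge in $C^1$ as $t\to T$. Their limits have the same tangent plane at the origin, since a transversal crossing would already be present before time $T$. They are therefore disjoint graphs over a common ball, and so they are ordered. Two consecutive sheets contradict Proposition \ref{prop_gap}.\qed

\subsection{Classical solutions}
We prove Corollary \ref{cor}. Let $\omega$ equal $\omega^\pm$ in $\Omega^\pm(t)$ and zero outside $\D$, and suppose that $\|\omega\|_{L^{d+1}}$ is integrable in time. For $d=3$, the vorticity remains tangent to the boundaries, so $\div\omega=0$ in $\R^3$. The Biot--Savart field $v$ of $\omega$ satisfies
$$\|v\|+\|\nabla v\|_{L^{d+1}}\le C\|\omega\|_{L^{d+1}}\,,$$
and the fields $w^\pm=u^\pm-v$ are curl-free and harmonic.

On $\Gamma(t)$, both velocities are bounded, by \eqref{bounds} and Lemma \ref{lem_U}. On $\p\D$, the div-curl estimate in a fixed collar gives $|u^-|\le C(\|\omega\|_{L^{d+1}}+\|u^-\|_{L^2})$, and the last norm is bounded by conservation of energy. The maximum principle now gives $\|w^\pm\|\le C(1+\|\omega\|_{L^{d+1}})$. By Theorem \ref{thm3}, no splash occurs.\qed

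\begin{thebibliography}{99}

\bibitem{Bu} A. Bulut, {\it Non-existence of splash singularities for the two-fluid Euler--Navier--Stokes system}, arXiv:2109.15289.

\bibitem{CCFGG1} A. Castro, D. C\'ordoba, C. Fefferman, F. Gancedo, and J. G\'omez-Serrano, {\it Finite time singularities for the free boundary incompressible Euler equations}, Ann. of Math. {\bf 178} (2013), 1061--1134.

\bibitem{CCFGG2} A. Castro, D. C\'ordoba, C. Fefferman, F. Gancedo, and J. G\'omez-Serrano, {\it Finite time singularities for water waves with surface tension}, J. Math. Phys. {\bf 53} (2012), 115622.

\bibitem{CCS} C.-H. A. Cheng, D. Coutand, and S. Shkoller, {\it On the motion of vortex sheets with surface tension in three-dimensional Euler equations with vorticity}, Comm. Pure Appl. Math. {\bf 61} (2008), 1715--1752.

\bibitem{CL} A. Cheskidov and X. Luo, {\it Sharp nonuniqueness for the Navier--Stokes equations}, Invent. Math. {\bf 229} (2022), 987--1054.

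\bibitem{Ch} A. Choffrut, {\it h-principles for the incompressible Euler equations}, Arch. Ration. Mech. Anal. {\bf 210} (2013), 133--163.

\bibitem{CEG} D. C\'ordoba, A. Enciso, and N. Grubic, {\it Self-intersecting interfaces for stationary solutions of the two-fluid Euler equations}, Ann. PDE {\bf 7} (2021); arXiv:1906.02612.

\bibitem{Co} D. Coutand, {\it Finite-time singularity formation for incompressible Euler moving interfaces in the plane}, Arch. Ration. Mech. Anal. {\bf 232} (2019), 337--387.

\bibitem{CS1} D. Coutand and S. Shkoller, {\it On the finite-time splash and splat singularities for the 3-D free-surface Euler equations}, Comm. Math. Phys. {\bf 325} (2014), 143--183.

\bibitem{CS2} D. Coutand and S. Shkoller, {\it On the impossibility of finite-time splash singularities for vortex sheets}, Arch. Ration. Mech. Anal. {\bf 221} (2016), 987--1033; arXiv:1407.1479.

\bibitem{DS1} C. De Lellis and L. Sz\'ekelyhidi Jr., {\it The Euler equations as a differential inclusion}, Ann. of Math. {\bf 170} (2009), 1417--1436.

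\bibitem{DS2} C. De Lellis and L. Sz\'ekelyhidi Jr., {\it Dissipative continuous Euler flows}, Invent. Math. {\bf 193} (2013), 377--407.

\bibitem{EPP} A. Enciso, J. Pe\~nafiel-Tom\'as, and D. Peralta-Salas, {\it An extension theorem for weak solutions of the 3d incompressible Euler equations and applications to singular flows}, Forum Math. Pi {\bf 13} (2025).

\bibitem{FIL} C. Fefferman, A. D. Ionescu, and V. Lie, {\it On the absence of splash singularities in the case of two-fluid interfaces}, Duke Math. J. {\bf 165} (2016), 417--462.

\bibitem{Ga} G. P. Galdi, {\it An Introduction to the Mathematical Theory of the Navier--Stokes Equations}, 2nd ed., Springer, 2011.

\bibitem{Hao} C. Hao, {\it A conditional no-splash criterion for two-fluid Euler--MHD interface}, arXiv:2610.38555.

\bibitem{IO} P. Isett and S.-J. Oh, {\it On nonperiodic Euler flows with H\"older regularity}, Arch. Ration. Mech. Anal. {\bf 221} (2016), 725--804.

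\bibitem{IV} P. Isett and V. Vicol, {\it H\"older continuous solutions of active scalar equations}, Ann. PDE {\bf 1} (2015).

\bibitem{JZ} J. Jeon and A. Zlato\v s, {\it An improved regularity criterion and absence of splash-like singularities for g-SQG patches}, Anal. PDE {\bf 17} (2024); arXiv:2112.00191.

\bibitem{KL} A. Kiselev and X. Luo, {\it On nonexistence of splash singularities for the $\alpha$-SQG patches}, J. Nonlinear Sci. {\bf 33} (2023); arXiv:2111.13794.

\bibitem{MS} F. Mengual and L. Sz\'ekelyhidi Jr., {\it Dissipative Euler flows for vortex sheet initial data without distinguished sign}, Comm. Pure Appl. Math. {\bf 76} (2023), 163--221.

\bibitem{Na} J. Nash, {\it $C^1$ isometric imbeddings}, Ann. of Math. {\bf 60} (1954), 383--396.

\bibitem{SZ} J. Shatah and C. Zeng, {\it Local well-posedness for fluid interface problems}, Arch. Ration. Mech. Anal. {\bf 199} (2011), 653--705.

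\bibitem{St} V. N. Starovoitov, {\it Behavior of a rigid body in an incompressible viscous fluid near a boundary}, in Free Boundary Problems (Trento, 2002), Internat. Ser. Numer. Math. {\bf 147}, Birkh\"auser, 2004, 313--327.

\bibitem{Ste} E. M. Stein, {\it Singular Integrals and Differentiability Properties of Functions}, Princeton University Press, 1970.

\end{thebibliography}

\end{document}
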